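\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[left=1.4in,top=1in,right=1.4in,bottom=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\OO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
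\newcommand{\Req}{\mathrm R}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Var}{\mathrm{Var}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\spe}{sp}

\begin{document}

\title[Stably birational cubic hypersurfaces]{Stably birational cubic hypersurfaces and their reductions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth complex cubic hypersurface, of any dimension, is
either stably rational or stably birational to at most countably many
smooth cubic hypersurfaces. No genericity assumption is made, and the
cubic may have universally trivial Chow group of $0$-cycles. In
arbitrary characteristic the same holds with universal
$\Req$-triviality in place of stable rationality.
\end{abstract}

\maketitle

\section{Introduction}

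The specialization method of Voisin \cite{Voi15} and
Colliot-Th\'el\`ene--Pirutka \cite{CTP16} disproves stable rationality
by finding an obstruction on a special fibre. Auel, Bigazzi, B\"ohning
and Graf von Bothmer \cite{ABBB18a}, \cite{ABBB18b} added to these
obstructions the $2$-torsion Brauer classes on conic bundles in
characteristic two. By recent work of Hotchkiss \cite{Hot26} and of
B\"ohning, Graf von Bothmer, Pirutka and Zhang \cite{BBPZ26}, the method
now covers very general complex hypersurfaces of every degree at least
four. Cubics are much less understood. The very general cubic threefold
is not stably rational \cite{EGS25}, there are stably rational smooth
cubics in every dimension at least two \cite{TZ26}, and there are many
families on which all obstructions coming from $0$-cycles vanish
\cite{Voi17}.

In this paper we ask when two smooth cubics are stably birational to
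each other. We prove that (1) in characteristic zero, a smooth cubic
that is not stably rational is stably birational to at most countably
many smooth cubics; (2) if such a cubic is stably birational to any
variety defined over an algebraically closed subfield, then it is itself
defined over that subfield; and (3) both statements hold in every
characteristic for cubics that are not universally $\Req$-trivial, the
variety in (2) being then assumed smooth and projective. Statement (1)
is also a criterion for stable rationality: a cubic that can be deformed
nontrivially inside its stable birational class is stably rational.

Earlier results of this kind concern very general members. Shinder
\cite{Shi19} proved that, if one smooth hypersurface of given degree and
dimension is stably irrational, then two very general ones are not
stably birational; see also \cite{Sch19}, \cite{NO22}. Voisin
\cite{Voi26} proved that a smooth cubic threefold stably birational to a
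very general one is isomorphic to it. For very general threefolds her
conclusion is sharper than ours. Our theorem applies to every smooth
cubic in every dimension, including those with a decomposition of the
diagonal, whose stable birational classes cannot be told apart by
$0$-cycles. We do not decide whether very general cubics of dimension at
least four are stably rational, and we do not know whether ``countably
many'' can be replaced by ``finitely many''. The paper is organized as
follows.

In Section~\ref{sBackground} we recall what we need about
$\Req$-equivalence and about the invariant theory of cubic forms.

Section~\ref{sSingular} contains the geometric input. At every singular
point of a semistable cubic, closed or not, the quadratic part of the
equation contains a hyperbolic plane.

In Section~\ref{sReduction} we deduce a sufficient condition for
potentially good reduction that depends only on the stable birational
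class of the cubic. No resolution of singularities is used beyond
dimension two, so the result holds in mixed characteristic and in
characteristic two. In particular, no degenerating family of cubics is
stably birational to a family with one of the special fibres used in
\cite{ABBB18b}.

In Section~\ref{sVolume} we refine this in characteristic zero, using
the motivic volume in the manner of Nicaise and Shinder \cite{NS19}.

In Section~\ref{sTorelli} we prove the main result,
Theorem~\ref{tMain}, by combining the previous two sections with the
fact that the moduli space of smooth cubics is affine.

\section{Background on R-equivalence and cubic forms}\label{sBackground}

Throughout, a \emph{cubic} is a cubic hypersurface in $\P^{n+1}$ with
$n\geq 2$. Two varieties $X$ and $Y$ are \emph{stably birational} if
$X\times\P^m$ is birational to $Y\times\P^{m'}$ for some $m,m'$.

\subsection{R-equivalence.}

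Let $Y$ be a proper scheme over a field $\kappa$. Then
\emph{$\Req$-equivalence} is the equivalence relation $\sim$ on
$Y(\kappa)$ generated by $\gamma(s)\sim\gamma(s')$, for morphisms
$\gamma\colon\P^1_\kappa\to Y$ and $s,s'\in\P^1(\kappa)$. One calls $Y$
\emph{universally $\Req$-trivial} if $Y(L)/\Req$ has exactly one element
for every field extension $L/\kappa$.

If $\cY$ is proper over a discrete valuation ring $O$ with fraction
field $F$ and residue field $\kappa$, reduction of points induces a map
\[
\spe_O\colon \cY(F)/\Req\longrightarrow\cY(\kappa)/\Req ,
\]
see \cite{Kol04} or \cite[Lemma~2.8]{FL26}. The remaining facts in this
subsection are also known, cf.\ \cite{Kol04} and \cite{KS15} with its
appendices. We include the short proofs because we need them in mixed
characteristic.

\begin{lemma}\label{lSurface}
Let $A$ be either a regular local ring of dimension two, or the ring
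$O[[u,v]]/(uv-\epsilon)$, where $O$ is a complete discrete valuation
ring and $\epsilon\neq0$ lies in its maximal ideal. Let $\kappa$ be the
residue field of $A$, let $\cY$ be proper over $A$, and let
$y\in\cY(\Frac A)$. Then there is a proper birational morphism
$S\to\Spec A$, an isomorphism away from the closed point, such that $y$
extends to a morphism $S\to\cY$ and all $\kappa$-points of the closed
fibre of $S$ are $\Req$-equivalent.
\end{lemma}

\begin{proof}
In the second case we first pass to the minimal resolution. Its closed
fibre is a point or a chain of copies of $\P^1_\kappa$ meeting in
$\kappa$-points. In both cases the indeterminacy of $y$ is then removed
by successively blowing up closed points \cite[Tag~0C5H]{Stacks}. Each
blow-up preserves the property of the closed fibre. Indeed, nonconstant
morphisms from $\P^1_\kappa$ lift to the blow-up. If the centre is not a
$\kappa$-point, the set of $\kappa$-points does not change. If it is,
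the points above it lie on an exceptional $\P^1_\kappa$.
\end{proof}

\begin{proposition}\label{pSpecialization}
For every regular local ring $A$ with residue field $\kappa$ and every
proper $A$-scheme $\cY$ there is a map
$\spe_A\colon\cY(\Frac A)/\Req\to\cY(\kappa)/\Req$ such that:
\begin{enumerate}
\item a point of $\cY(A)$ is sent to the class of its reduction;
\item if $\p\subset A$ is a prime ideal and $A/\p$ is regular, then
$\spe_A=\spe_{A/\p}\circ\spe_{A_\p}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We argue by induction on $\dim A$ and may assume $\dim A\geq2$. Let $\m$
be the maximal ideal, choose $a\in\m\setminus\m^2$, and put
$\spe_A=\spe_{A/a}\circ\spe_{A_{(a)}}$. Both properties follow once this
is shown to be independent of $a$, since a prime as in (2) is generated
by part of a regular system of parameters.

It suffices to compare elements $a,b$ that are linearly independent in
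$\m/\m^2$, because two dependent ones are both independent of a third.
Applying (2) to $A/a$ and $A/b$, we may replace $A$ by its localization
at $(a,b)$, so $\dim A=2$. Given $y$, take $S$ as in
Lemma~\ref{lSurface}. The two iterated specializations of $y$ are the
images in $\cY$ of the closed points of the strict transforms of $V(a)$
and $V(b)$. These are $\kappa$-points of the closed fibre of $S$, hence
$\Req$-equivalent.
\end{proof}

\begin{lemma}\label{lGeneric}
Let $Y$ be a proper variety over an algebraically closed field $k$.
\begin{enumerate}
\item If $E/k$ is finitely generated and purely transcendental, every
point of $Y(E)$ is $\Req$-equivalent to a point of $Y(k)$.
\item If $Y$ is smooth and the generic point $\eta\in Y(k(Y))$ is
$\Req$-equivalent to a point $y_0\in Y(k)$, then $Y$ is universally
$\Req$-trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
A point $y\in Y(E'(t))$ is a morphism $\gamma\colon\P^1_{E'}\to Y$, and
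over $E'(t)$ we have $y=\gamma(t)\sim\gamma(0)$. This gives (1) by
induction. For (2), let $y\in Y(L)$ and let $A=\OO_{Y_L,y}$. Applying
$\spe_A$ to $\eta\sim y_0$ gives $y\sim y_0$.
\end{proof}

\subsection{Cubic forms.}

Semistability of cubic forms in $n+2$ variables refers to the action of
$\mathrm{SL}_{n+2}$. We use the following standard facts, which hold in
all characteristics.

\begin{enumerate}
\item[(G1)] Suppose that, in some coordinates, the variables can be
given integer weights with negative sum such that every monomial of $f$
has nonnegative weight. Then $f$ is not semistable. This is the easy
direction of the Hilbert--Mumford criterion: after subtracting the
average weight, every monomial has positive weight.
\item[(G2)] Smooth cubics are stable, and the discriminant is an
invariant \cite[Prop.~4.2]{MFK94}. Hence over an algebraically closed
field there is an \emph{affine} moduli variety $M_n$ of smooth cubics of
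dimension $n$. Its points over any algebraically closed extension are
the projective equivalence classes of such cubics.
\item[(G3)] Let $R$ be a complete discrete valuation ring with
algebraically closed residue field, and let $X$ be a smooth cubic over
its fraction field $K$. After a finite extension of $K$ and a linear
change of coordinates, $X$ has an equation with coefficients in $R$
whose reduction is semistable. See \cite[Lemma~5.3]{Mum77} and, in mixed
characteristic, \cite{Ses77}, \cite{Bur92}.
\end{enumerate}

\begin{definition}
In the setting of (G3), we say that $X$ has \emph{potentially good
reduction} if the reduction can be chosen to be smooth. Otherwise we say
that $X$ is \emph{degenerating}.
\end{definition}

\section{Singular points of semistable cubics}\label{sSingular}

Let $k$ be an algebraically closed field of any characteristic, let $V$
be a $k$-vector space of dimension $n+2$, and let $f$ be a cubic form on
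$V$ with associated cubic $X_0$. We expand
\[
f(x+v)=f(x)+df_x(v)+q_x(v)+f(v).
\]
Here $q_x$ is a quadratic form depending linearly on $x$, and
\begin{equation}\label{fReciprocity}
q_x(v)=df_v(x).
\end{equation}
Let $b_x$ be the bilinear form associated with $q_x$. If $x$ is a
scheme-theoretic point of $X_0$, we represent it by a vector in
$V\otimes k(x)$. Then $q_x$ and $b_x$ are forms over $k(x)$, well
defined up to a scalar.

\begin{proposition}\label{pHyperbolic}
Let $f$ be semistable and let $x$ be any scheme-theoretic point of the
singular locus of $X_0$. Then there are vectors $y,z\in V$ with
\[
q_x(y)=0,\qquad b_x(y,z)\neq0 .
\]
\end{proposition}

\begin{proof}
Let $\Sigma\subset V$ be the cone over the closure of $x$. Let $\Lambda$
be its linear span, of dimension $r\geq1$, and put
\[
N=\{\,y\in V \mid q_s(y)=0\text{ for all }s\in\Lambda\,\}.
\]
The set $N$ is defined by $r$ homogeneous equations, so it has
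codimension at most $r$. It contains $\Sigma$ by \eqref{fReciprocity},
since $df_y=0$ for $y\in\Sigma$.

Every $y\in N$ satisfies $q_x(y)=0$. If the proposition fails, then
$b_x(y,\cdot)=0$ for all $y\in N$. As $b_s$ is linear in $s$, it follows
that $b_s(y,\cdot)=0$ for all $s\in\Lambda$ and $y\in N$. Hence $N$ is a
linear subspace, it contains $\Lambda$, and each $q_s$ with
$s\in\Lambda$ descends to $V/N$.

Choose a basis $e_1,\dots,e_r\in\Sigma$ of $\Lambda$, extend it to a
basis of $N$, and then to a basis of $V$. Call the three groups of
coordinates $a_i$, $u_j$ and $w_1,\dots,w_c$, so that $c\leq r$. Since
$e_i$ is a singular point, $f$ has degree at most one in $a_i$. Moreover
$\partial f/\partial a_i=q_{e_i}$ involves only the variables $w$. Thus
every monomial of $f$ containing some $a_i$ has the form $a_iw_jw_l$.

Give the variables $a$, $u$, $w$ the weights $-2$, $0$, $1$. Every
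monomial of $f$ then has nonnegative weight, and the weights add up to
$c-2r<0$. This contradicts (G1).
\end{proof}

\begin{corollary}\label{cRational}
A singular semistable cubic is integral and rational.
\end{corollary}

\begin{proof}
If $f$ were divisible by a linear form $x_0$, we could give $x_0$ weight
$2$ and the other $n+1\geq3$ variables weight $-1$, contradicting (G1).
So $X_0$ is integral. By Proposition~\ref{pHyperbolic} a closed singular
point has multiplicity exactly two, and projection from it is
birational.
\end{proof}

\begin{example}
The cubic $a_1w_1^2+\dots+a_rw_r^2=0$ is singular along the linear space
$w=0$. At the generic point of that space the transversal quadratic form
is the anisotropic form $\langle a_1,\dots,a_r\rangle$. Singularities of
this kind, with anisotropic transversal form, are the source of the
obstruction for quartics in \cite{BBPZ26}. Proposition~\ref{pHyperbolic}
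says that on cubics they occur only on unstable models.
\end{example}

We will apply Proposition~\ref{pHyperbolic} through the following form
of the Morse lemma, which is valid also in residue characteristic two.

\begin{lemma}\label{lMorse}
Let $O$ be a complete discrete valuation ring with maximal ideal $\m$.
Let $\phi\in O[\alpha,\beta]$ have degree at most three, with reduction
\[
\overline B\alpha\beta+\overline D\beta^2+(\text{cubic terms}),
\qquad \overline B\neq0 .
\]
Then $\phi$ has a unique critical point $(\alpha_0,\beta_0)\in\m\times\m$.
Moreover, there are $u,v\in O[[\alpha,\beta]]$ such that
$O[[u,v]]=O[[\alpha,\beta]]$ and
\[
\phi=uv+\phi(\alpha_0,\beta_0).
\]
\end{lemma}

\begin{proof}
The Hessian determinant at the origin reduces to $-\overline B^2$, so
the first assertion is Hensel's lemma. Translate the critical point to
the origin. We can then write
\[
\phi-\phi(0,0)=A'\alpha^2+B\alpha\beta+D'\beta^2,
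\]
where $B\in O^\times$, the polynomials $A',D'$ have degree at most one,
and $A'(0,0)\in\m$. By Hensel's lemma the equation
$A'-B\lambda+D'\lambda^2=0$ has a unique solution $\lambda$ in the
maximal ideal of $O[[\alpha,\beta]]$. Put
\begin{equation}\label{fUV}
u=\beta+\lambda\alpha,\qquad v=(B-D'\lambda)\alpha+D'\beta .
\end{equation}
Then $uv=\phi-\phi(0,0)$. The series $u,v$ have no constant term, and
their linear parts reduce to the independent forms $\beta$ and
$\overline B\alpha+\overline D\beta$.
\end{proof}

\section{Reductions in arbitrary characteristic}\label{sReduction}

In this Section, $R$ is a complete discrete valuation ring with fraction
field $K$ and algebraically closed residue field $k$. There is no
restriction on the characteristics.

\begin{theorem}\label{tReduction}
Let $\cY$ be a proper flat $R$-scheme with geometrically integral fibres
$Y$ over $K$ and $Y_0$ over $k$. Suppose that $Y$ is stably birational
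over $\overline K$ to a degenerating smooth cubic $X$. Then the generic
point $\eta\in Y_0(k(Y_0))$ is $\Req$-equivalent to a point of $Y_0(k)$.
In particular, if $Y_0$ is smooth, it is universally $\Req$-trivial.
\end{theorem}

\begin{proof}
A finite extension of $K$ does not change $Y_0$. By (G3) we may
therefore assume that $X$ has a model $\cX=\{\Phi=0\}\subset\P^{n+1}_R$
whose special fibre $X_0$ is semistable, and necessarily singular. We
may also assume that a birational map
$X\times\P^m\dashrightarrow Y\times\P^{m'}$ is defined over $K$.

Put $\cZ=\cX\times\P^m$, with fibres $Z$ and $Z_0$, and let
$\rho\colon Z\dashrightarrow Y$ be the induced rational map. By
Corollary~\ref{cRational}, $Z_0$ is integral and rational. The local
ring of $\cZ$ at the generic point of $Z_0$ is thus a discrete valuation
ring, and $\rho$ has a reduction $\rho_0\in Y_0(k(Z_0))$. By
Lemma~\ref{lGeneric} we have $\rho_0\sim y_0$ for some $y_0\in Y_0(k)$.
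We prove the following.

\smallskip
\noindent\textbf{Claim.} \emph{Let $O$ be a discrete valuation ring
dominating $R$, with residue field $\kappa$. Let $P\in\cZ(O)$ be a point
whose generic point lies in the domain of $\rho$. Then the reduction of
$\rho(P)$ is $\Req$-equivalent to $y_0$ in $Y_0(\kappa)$.}
\smallskip

Let $\pi$ be a uniformizer of $O$ and let $\overline P\in Z_0(\kappa)$
be the reduction of $P$.

\textbf{Step 1.} Suppose that $\overline P$ is a smooth point of $Z_0$.
The local ring $A$ of $\cZ_O$ at $\overline P$ is regular, with residue
field $\kappa$, and $\rho$ is a point of $\cY(\Frac A)$. We compute
$\spe_A(\rho)$ in two ways, using Proposition~\ref{pSpecialization}.

Let $\p$ be the ideal of the section $P$, so that $A/\p=O$. Then
$\spe_{A_\p}(\rho)=\rho(P)$, and $\spe_A(\rho)$ is the class of the
reduction of $\rho(P)$. On the other hand, let $\q=\pi A$. The ring
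$A/\q$ is regular, and $\spe_{A_\q}(\rho)$ is the class of $\rho_0$ over
$\kappa(Z_0)$, which is that of $y_0$. Hence $\spe_A(\rho)$ is the class
of $y_0$.

\textbf{Step 2.} Suppose that $\overline P$ is a singular point. We may
assume that $O$ is complete. Write $P=(p,w)$, where $p\in O^{n+2}$ is a
primitive vector and $w\in\P^m(O)$. The reduction of $p$ lies over a
singular point $x$ of $X_0$. Choose $y,z$ as in
Proposition~\ref{pHyperbolic} and lift them to $R^{n+2}$. The polynomial
\[
\phi(\alpha,\beta)=\Phi(p+\alpha y+\beta z)
\]
vanishes at the origin and satisfies the hypotheses of
Lemma~\ref{lMorse}. Hence
\[
A'=O[[\alpha,\beta]]/(\phi)\simeq O[[u,v]]/(uv-\epsilon)
\]
for some $\epsilon\in\pi O$. The pair $(p+\alpha y+\beta z,\,w)$ is an
$A'$-point of $\cZ$. Its restriction to the section
$\sigma=\{\alpha=\beta=0\}$ is $P$.

If $\epsilon\neq0$, put $A=A'$. If $\epsilon=0$, the section $\sigma$
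lies on one of the two components of $\Spec A'$, say on $v=0$, and we
put $A=A'/(v)=O[[u]]$. In both cases $A$ is a ring as in
Lemma~\ref{lSurface}. The preimage in $\Spec A$ of the domain of $\rho$
is open and meets $\sigma$, so $\rho$ defines a point of $\cY(\Frac A)$.
Let $g\colon S\to\cY$ be its extension given by that lemma.

Let $\q=(\pi,v)\subset A$. Then $A/\q=\kappa[[u]]$, and $A_\q$ is a
discrete valuation ring dominating $R$. The derivative
$\partial\phi/\partial v=u$ does not lie in $\q$. So some partial
derivative of $\Phi$ is nonzero at the image of $\q$, and this image is
a smooth point of $Z_0$. By Step 1, applied to $A_\q$, we have
$g(\q)\sim y_0$ in $Y_0(\kappa((u)))$.

Let $s$ and $s'$ be the closed points of the strict transforms in $S$ of
$V(\q)$ and of $\sigma$. Specializing along $\kappa[[u]]$ gives
$g(s)\sim y_0$ in $Y_0(\kappa)$. Both $s$ and $s'$ are $\kappa$-points of
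the closed fibre of $S$, so $g(s')\sim g(s)$. Since $g(s')$ is the
reduction of $\rho(P)$, the Claim follows.

\textbf{Step 3.} Let $O$ be the local ring of $\cY\times\P^{m'}$ at the
generic point of its special fibre. It is a discrete valuation ring with
fraction field $K(Z)$ and residue field $k(Y_0)(t_1,\dots,t_{m'})$. By
properness the generic point of $Z$ extends to a point $P\in\cZ(O)$, and
the reduction of $\rho(P)$ is $\eta$. The Claim gives $\eta\sim y_0$
over $k(Y_0)(t_1,\dots,t_{m'})$. Specializing the $t_i$ to zero one at a
time, we get $\eta\sim y_0$ over $k(Y_0)$. The last assertion of the
Theorem follows from Lemma~\ref{lGeneric}.
\end{proof}

\begin{corollary}\label{cBrauer}
Let $\cY$ be a proper flat $R$-scheme with geometrically integral
fibres. Suppose that the special fibre has a universally $\CH_0$-trivial
resolution $\widetilde Y_0\to Y_0$ with $\Br(\widetilde Y_0)\neq0$. Then
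the geometric generic fibre of $\cY$ is not stably birational to a
degenerating cubic of any dimension.
\end{corollary}

\begin{proof}
Otherwise Theorem~\ref{tReduction} shows that $\eta$ is rationally
equivalent to a $k$-point on $(Y_0)_{k(Y_0)}$. Since the resolution is
universally $\CH_0$-trivial, the same holds on $\widetilde Y_0$. So
$\widetilde Y_0$ is universally $\CH_0$-trivial, and
$\Br(\widetilde Y_0)=0$ by \cite[Thm.~1.1]{ABBB18a}.
\end{proof}

This applies in particular when $Y_0$ is the conic bundle in
characteristic two of \cite[\S6]{ABBB18b}.

\section{The motivic volume in characteristic zero}\label{sVolume}

In this Section, $k$ is algebraically closed of characteristic zero and
$K=\bigcup_d k((t^{1/d}))$ is the field of Puiseux series, with
valuation $\val$, valuation ring $R$ and maximal ideal $\m$. We write
$\LL=[\A^1]$ in the Grothendieck ring of varieties. By the theorem of
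Larsen and Lunts \cite{LL03}, two smooth projective varieties over $k$,
or over $K$, are stably birational if and only if their classes are
congruent modulo $\LL$.

A set of $K$-points of a $K$-variety is \emph{semialgebraic} if it is a
finite Boolean combination of sets $\{\val(g)\leq\val(h)\}$, with $g,h$
regular functions on an affine open subset. By quantifier elimination,
every set definable in the language of valued fields is semialgebraic.
For an $R$-scheme $\cZ$ of finite type and a subvariety $S$ of its
special fibre, let $T_\cZ(S)\subset\cZ(R)$ be the set of points reducing
into $S$. We use the following result of Hrushovski and Kazhdan
\cite{HK06}, in the form given in \cite{NPS18}.

\begin{theorem}\label{tHK}
One can attach to every semialgebraic set $T$ a class
$\Vol(T)\in K_0(\Var_k)$ that is additive on disjoint unions,
multiplicative on products and invariant under bijections with
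semialgebraic graph, and such that $\Vol(T_\cZ(S))=[S]$ whenever $\cZ$
is smooth over $R$.
\end{theorem}

In particular $\Vol(\m)=1$ and $\Vol(R)=\Vol(K)=\LL$. So
$Z\mapsto\Vol(Z(K))$ defines a ring homomorphism
$K_0(\Var_K)/\LL\to K_0(\Var_k)/\LL$.

\begin{proposition}\label{pVolume}
Let $X$ be a degenerating smooth cubic over $k((t))$. Then
\[
\Vol(X(K))\equiv1\pmod\LL .
\]
\end{proposition}

\begin{proof}
Choose a model $\cX=\{\Phi=0\}$ over $R$ whose special fibre
$X_0=\{f=0\}$ is semistable and singular. We first show that
$\Vol(X(K))\equiv[X_0]$. Theorem~\ref{tHK} takes care of the smooth
locus of $X_0$. By Noetherian induction, it therefore suffices to find,
for every scheme-theoretic singular point $x$, a dense open subset $S$
of its closure such that
\begin{equation}\label{fTube}
\Vol(T_\cX(S))\equiv[S]\pmod\LL .
\end{equation}

\textbf{Step 1.} Choose $y,z\in V$ as in Proposition~\ref{pHyperbolic}.
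The form $b_x$ is nondegenerate on the plane spanned by $y$ and $z$,
whereas $b_x(x,\cdot)=2\,df_x=0$. So $x$ does not lie in that plane, and
there is a linear form $\ell$ on $V$ with $\ell(y)=\ell(z)=0$ and
$\ell(x)\neq0$. We work in the affine chart $\A^{n+1}=\{\ell=1\}$. Let
$S$ be the set of points $s$ of this chart that lie in the closure of
$x$ and satisfy $b_s(y,z)\neq0$. Note that $q_s(y)=0$ on $S$.

Let $\cW\subset\A^{n+1}_R$ be the locally closed subscheme on which
$\partial_y\Phi=\partial_z\Phi=0$ and the Hessian of $\Phi$ in the
directions $y,z$ is invertible. It is smooth over $R$, and its special
fibre contains $S$. Thus $W=T_\cW(S)$ has volume $[S]$.

We now apply Lemma~\ref{lMorse} to the restrictions of $\Phi$ to the
affine planes with directions $y,z$. This is allowed because each point
of $\A^{n+1}(R)$ is defined over a complete subring $k[[t^{1/d}]]$. By
the first part of the lemma, the map
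\[
\m\times\m\times W\longrightarrow T_{\A^{n+1}}(S),\qquad
(\alpha,\beta,p)\longmapsto p+\alpha y+\beta z,
\]
is a bijection. By the second part, for each $p\in W$ the formulas
\eqref{fUV} define a bijection $(\alpha,\beta)\mapsto(u,v)$ of
$\m\times\m$ with
\[
\Phi(p+\alpha y+\beta z)=uv+\Phi(p).
\]
These formulas are semialgebraic in $(\alpha,\beta,p)$, because
$\lambda$ is the unique root in $\m$ of a quadratic equation whose
coefficients are polynomials in $(\alpha,\beta,p)$. Put
$g=-\Phi\colon W\to\m$. We conclude that $T_\cX(S)$ is in semialgebraic
bijection with
\[
T=\{(u,v,p)\in\m\times\m\times W \mid uv=g(p)\}.
\]

\textbf{Step 2.} Let $W_0\subset W$ be the zero set of $g$ and let $W_1$
be its complement. The part of $T$ where $u=0$ is $\m\times W_0$. The
part where $u\neq0$ projects bijectively onto
\[
D=\{(u,p)\in\m\times W \mid \val(u)<\val(g(p))\}.
\]
The complement of $D$ in $\m\times W$ consists of $\{0\}\times W_0$ and
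of the pairs $(c\,g(p),p)$ with $c\in R$ and $p\in W_1$. Hence
$\Vol(D)=[S]-\Vol(W_0)-\LL\Vol(W_1)$, and
\[
\Vol(T)=\Vol(W_0)+\Vol(D)=[S]-\LL\Vol(W_1).
\]
This proves \eqref{fTube}.

\textbf{Step 3.} It remains to show that $[X_0]\equiv1$. Put a closed
singular point at $(1:0:\dots:0)$ and write $f=x_0q+c$, with forms $q,c$
in $x_1,\dots,x_{n+1}$. Projection from that point gives
\[
[X_0]=1+[\P^n]-[\{q=0\}]+\LL\,[\{q=c=0\}].
\]
By Proposition~\ref{pHyperbolic} we may assume that
$q=x_1x_2+q'(x_3,\dots,x_{n+1})$. The quadric $q=0$ is then the disjoint
union of a copy of $\A^{n-1}$, where $x_1\neq0$, and a projective cone.
So its class is congruent to $1$, and hence so is $[X_0]$.
\end{proof}

\begin{remark}
For isolated ordinary double points, the congruence \eqref{fTube} is due
to Nicaise and Shinder \cite{NS19}. Step 2 is a case of the motivic
Thom--Sebastiani formula, cf.\ \cite{NP19}; what matters here is that
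$\LL$ is not inverted. The induction also has to pass through the
non-closed singular points, where the residue field is not algebraically
closed. This is why Proposition~\ref{pHyperbolic} is needed in its full
form.
\end{remark}

\begin{corollary}\label{cSmoothFamily}
Let $\cY$ be smooth and projective over $k[[t]]$, with geometrically
connected fibres. If its geometric generic fibre is stably birational to
a degenerating smooth cubic $X$, then its special fibre $Y_0$ is stably
rational.
\end{corollary}

\begin{proof}
By the theorem of Larsen and Lunts over $K$ and by
Proposition~\ref{pVolume},
\[
[Y_0]=\Vol(\cY(K))\equiv\Vol(X(K))\equiv1\pmod\LL .
\]
The same theorem over $k$ gives the result.
\end{proof}

\section{Stably birational cubics}\label{sTorelli}

We can now prove the main result.

\begin{theorem}\label{tMain}
Let $k$ be an algebraically closed field and let $X$ be a smooth cubic
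over $k$. If $\mathrm{char}\,k=0$, assume that $X$ is not stably
rational. If $\mathrm{char}\,k>0$, assume that $X$ is not universally
$\Req$-trivial.
\begin{enumerate}
\item Let $k_0\subset k$ be an algebraically closed subfield. If $X$ is
stably birational to $Y_k$ for some smooth projective variety $Y$ over
$k_0$, then $X$ is projectively equivalent to a cubic defined over $k_0$.
\item Up to projective equivalence, there are at most countably many
smooth cubics over $k$, of any dimension, that are stably birational
to $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $n=\dim X$ and consider the moduli variety $M_n$ over $k_0$. Suppose
that (1) fails. By (G2), the point of $M_n(k)$ defined by $X$ then does
not lie in $M_n(k_0)$.

Choose an isomorphism between dense open subsets of $X\times\P^m$ and
$Y_k\times\P^{m'}$. The cubic $X$ and this isomorphism are defined over
a finitely generated $k_0$-subalgebra of $k$, with spectrum $B$. After
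shrinking $B$, we have a family of smooth cubics $\cX\to B$ such that
both open subsets meet every fibre. So for every scheme-theoretic point
$b\in B$, the fibre $\cX_b$ is stably birational to $Y_{k_0(b)}$.

The classifying morphism $B\to M_n$ is not constant. Hence there is a
smooth connected curve $C\to B$ over $k_0$ on which it is not constant.
Since $M_n$ is affine, some regular function $h$ on $M_n$ pulls back to
a nonconstant function on $C$. This function has a pole at some point
$c$ of the smooth completion of $C$. Completing at $c$, we obtain a
smooth cubic $X'$ over $k_0((t))$ that is stably birational to
$Y_{k_0((t))}$ and satisfies $\val(h(X'))<0$.

A smooth model of $X'$ over a finite extension of $k_0[[t]]$ would give
an integral point of $M_n$, at which $h$ is integral. Therefore $X'$ is
degenerating.

Now take the constant family $\cY=Y\times\Spec k_0[[t]]$. In
characteristic zero, Corollary~\ref{cSmoothFamily} shows that $Y$ is
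stably rational, and hence so is $X$. In any characteristic,
Theorem~\ref{tReduction} shows that $Y$ is universally $\Req$-trivial.
This property is a stable birational invariant of smooth projective
varieties \cite{KS15}, see also \cite[Lemma~2.16]{FL26}, so $X$ has it
too. In both cases we contradict the hypothesis, which proves (1).

For (2), choose a countable algebraically closed subfield $k_0$ over
which $X$ is defined. A smooth cubic that is stably birational to $X$
satisfies the same hypothesis as $X$. By (1) it is projectively
equivalent to a cubic defined over $k_0$, and there are only countably
many of these.
\end{proof}

In characteristic zero, resolution of singularities allows $Y$ in (1) to
be any variety. We record two consequences over the complex numbers.

\begin{corollary}\label{cDichotomy}
Let $Z\subset M_n$ be an irreducible subvariety over $\C$. Then either
every cubic in $Z$ is stably rational, or a very general cubic in $Z$ is
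stably birational to only countably many smooth cubics. In particular,
if $\dim Z>0$ and the very general members of $Z$ are stably birational
to each other, then all members of $Z$ are stably rational.
\end{corollary}

\begin{proof}
By \cite{NS19}, the stably rational fibres of a smooth projective family
form a countable union of closed subsets of the base. So if some member
of $Z$ is not stably rational, a very general member is not, and
Theorem~\ref{tMain} applies to it.
\end{proof}

Corollary~\ref{cDichotomy} applies, for example, to every divisor of
special cubic fourfolds, and to every family of cubic threefolds with a
decomposition of the diagonal constructed in \cite{Voi17}.

\begin{corollary}\label{cField}
Let $X$ be a smooth complex cubic that is not stably rational, and let
$d$ be the transcendence degree over $\Q$ of the field generated by its
moduli point. Then $X$ is not stably birational to any variety defined
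over a field of transcendence degree less than $d$. In particular, a
smooth cubic that is stably birational to a variety defined over
$\overline\Q$ is either stably rational or itself defined over
$\overline\Q$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{tMain}(1) to the algebraic closure in $\C$ of the
field of definition.
\end{proof}

\begin{remark}
The stably rational cubics have to be excluded in Theorem~\ref{tMain}.
For instance, smooth cubics of dimension $2m$ containing two disjoint
linear spaces of dimension $m$ are rational, and they form a family with
positive-dimensional moduli.
\end{remark}

\end{document}
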